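# Determinant maximization over any matroid within a single-exponential factor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic polynomial-time algorithm for maximizing a determinant over the bases of an arbitrary matroid. For vectors in dimension $d$ and a matroid of rank $r$, the approximation factor is $e^{7k}$, where $k=\min(r,d)$. The best previous factor I know is $k^{O(k)}$. The new factor is optimal up to the constant in the exponent unless P = NP. We strengthen a relaxation resembling the generalized factorization bound of Ponte, Fampa and Lee by constraining dual multipliers, and round by following directions of positive curvature.

## 1. The problem and the result

Let $v_1,\dots,v_n\in\mathbb Q^d$ have Gram matrix $C$. Let $M$ be a matroid of rank $r$ on $[n]$, given by an independence oracle. *Determinant maximization* asks for a basis $B$ of $M$ maximizing

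$$\det C[B,B]\quad(\text{if } r\le d),\qquad\qquad \det\sum_{i\in B}v_iv_i^\top\quad(\text{if } r\ge d).$$

### Previous results

An *approximation* algorithm finds a good basis. An *estimation* algorithm only approximates the optimal value. Put $k=\min(r,d)$.

| Matroid | Factor | Type | Source |
|---|---|---|---|
| uniform | $e^{k}$ | approximation | Nikolov [2]; Singh–Xie [3] |
| partition | $e^{r}$ | estimation | Nikolov–Singh [4] |
| arbitrary | $e^{O(r)}$ | estimation | Anari–Oveis Gharan–Vinzant [7], after [5, 6] |
| arbitrary, $r\ge d$ | $O(d)^d$ | estimation | Madan–Nikolov–Singh–Tantipongpipat [8] |
| arbitrary, $r\le d$ | $r^{O(r)}$ | approximation | Brown–Laddha–Pittu–Singh–Tetali [9] |
| arbitrary, $r\ge d$ | $d^{O(d)}$ | approximation | Brown–Laddha–Pittu–Singh [10] |

For some $c>1$, a factor $c^k$ is NP-hard to achieve, even for uniform matroids [11].

I also have an uncertain recollection of a 2026 preprint, I believe by Sun and Vondrák, giving a randomized $e^{O(k)}$-approximation for partition matroids. Nothing from it is used here. All attributions are from memory, since I could not search the literature.

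The open problem is to find an $e^{O(k)}$-approximation for every matroid. For $r\gg d$, I know of no earlier $e^{O(d)}$ guarantee for general matroids even for estimation.

### New results

A real polynomial is *stable* if it does not vanish when all its variables lie in the open upper half-plane.

**Theorem 1.** Let $g$ be a multiaffine stable polynomial in $n$ variables, homogeneous of degree $t\ge1$, with nonnegative integer coefficients and an exact evaluation oracle. Let $M$ be any matroid on $[n]$. A deterministic algorithm, running in time polynomial in $n$ and $\log g(\mathbf 1)$, finds a basis $B$ with

$$g(\mathbf 1_B)\ge e^{-7t}\,\mathrm{OPT},\qquad \mathrm{OPT}:=\max_{B'\text{ a basis}}g(\mathbf 1_{B'}).$$

**Corollary 2.** Determinant maximization over an arbitrary matroid has a deterministic polynomial-time $e^{7\min(r,d)}$-approximation. In particular, the D-optimality criterion $\det(\cdot)^{1/d}$ has a constant-factor approximation under any matroid constraint.

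*Proof.* Scale the vectors to be integral, and let $V$ have rows $v_i^\top$. Write $e_t(X)$ for the $t$-th elementary symmetric function of the eigenvalues of $X$. Set

$$g(x)=e_t\big(V^\top \mathrm{Diag}(x)V\big)=\sum_{|S|=t}\det C[S,S]\,x^S,\qquad x^S:=\prod_{i\in S}x_i. \tag{1}$$

This is the coefficient of $\tau^{d-t}$ in the stable polynomial $\det(\tau\,\mathrm{Id}+\sum_i x_iv_iv_i^\top)$. Differentiation and specialization at zero preserve stability or give the zero polynomial [12]. So $g$ is stable or zero, and in the latter case every basis is optimal.

We can evaluate $g$ from a characteristic polynomial, and $g(\mathbf 1)\le(\operatorname{tr}C)^t$. For $t=\min(r,d)$, the value $g(\mathbf 1_B)$ is the required determinant. ∎

## 2. The approach

Ponte, Fampa and Lee [1] treat entropy sampling and D-optimal design as one problem. They apply a degree-$t$ spectral function to $X=V^\top\mathrm{Diag}(x)V$, with $t$ decoupled from the number of selected points. Building on [2], they then dualize twice to obtain the concave bound

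$$\Gamma_t(X)=\inf_{\Theta\succ0}\Big\{\operatorname{tr}(\Theta X)-t-\sum_{t\text{ smallest}}\log\lambda_j(\Theta)\Big\}.$$

The logarithm of (1) is a smooth version of their bound, because

$$\Gamma_t(X)\le\log e_t(X)\le\Gamma_t(X)+t.$$

The first inequality is Nikolov's Schur-concavity argument [2]. The second follows from
$$e_t(X)\prod_{t\text{ smallest}}\lambda_j(\Theta)\le e_t(\Theta^{1/2}X\Theta^{1/2})\le e^{\operatorname{tr}(\Theta X)}.$$

Under matroid constraints, this bound can be arbitrarily weak. Take $C=\mathrm{Diag}(1,1,\epsilon)$, $t=2$, and bases $\{1,3\}$ and $\{2,3\}$. Then $\mathrm{OPT}=\epsilon$, whereas $g(\frac12,\frac12,1)\ge\frac14$.

We keep the decoupled formulation. We dualize in the coordinates $\log x$ and retain the multipliers:

$$\log g(x)=\max_a\{f(a)+\langle a,\log x\rangle\},\qquad f(a)=\inf_{y>0}\{\log g(y)-\langle a,\log y\rangle\}.$$

The optimal multiplier $a$ is the mean of a random $t$-subset of the support of $x$. Hence $a\le x$ at binary points. Imposing this inequality at fractional points repairs the relaxation.

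To round, we add convex corrections of total size $O(t)$. We show that the current face of the feasible polytope then contains a direction of positive curvature, along which we can move without loss. This rounding is the main new ingredient.

Several other ideas are borrowed:

- The function $f$ is the logarithm of Gurvits's capacity, as used in [5–7].
- The constraint $a\le x$ is related to the relaxations of [4, 8] and to Cole and Gkatzelis's spending restriction for Nash social welfare.
- Sparsifying before rounding appears in [8].
- The dimension count is modelled on the iterative proof of matroid intersection [16].
- Walks guided by second derivatives are familiar from algorithmic discrepancy theory.

## 3. Preliminaries

Logarithms are natural, $0\log0=0$, and $\|\cdot\|$ is the Euclidean norm. Put $H(s)=-s\log s-(1-s)\log(1-s)$.

If $\mathrm{OPT}=0$, any basis is optimal. We therefore assume $t\le r$ and $\mathrm{OPT}\ge1$.

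### 3.1 Standard tools

**Stable polynomials.** A polynomial $g$ as in Theorem 1 satisfies $g\,\partial_i\partial_jg\le\partial_ig\,\partial_jg$ at real points [13]. It is also log-concave on the positive orthant [14].

**Convex optimization [15].** Consider a rational polytope with a polynomial-time separation oracle and defining inequalities of polynomial bit length. In polynomial time one can find the affine hull of the minimal face containing a given point, and intersect the polytope with a line. One can also maximize over it, to additive error $2^{-j}$, a polynomially bounded continuous concave function that can be evaluated to any precision in polynomial time. The running time is polynomial in the input size and $j$.

These results apply to the independence polytope

$$P=\{x\ge0:\ x(A)\le\operatorname{rank}_M(A)\text{ for all }A\subseteq[n]\}.$$

For $x\in P$, let $F(x)=\{i:0<x_i<1\}$. Let $W(x)$ be the linear space parallel to the minimal face of $P$ containing $x$.

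**Lemma 3.** Let $m=|F(x)|$. The space $W(x)$ is supported on $F(x)$ and has dimension at least $m/2$. If equality holds, then $W(x)\perp\mathbf 1$.

*Proof.* Integral coordinates are constant on the minimal face. By standard uncrossing [16, Ch. 5], the tight rank constraints are spanned by those of a chain of sets. Intersect the successive differences of this chain with $F(x)$ and discard empty sets. This gives disjoint sets $F_1,\dots,F_q$ such that

$$W(x)=\{u\in\mathbb R^{F(x)}:\ u(F_j)=0\text{ for all }j\}.$$

Each $x(F_j)$ is an integer, so $|F_j|\ge2$ and $q\le m/2$. If $q=m/2$, the sets $F_j$ partition $F(x)$. ∎

### 3.2 Making all coefficients positive

Let $p(y)=\sum_{S\subseteq E}c_Sy^S$, where $E\subseteq[n]$ and every $c_S>0$. For $y>0$, define the distribution $\mu_y(S)=c_Sy^S/p(y)$. Let $b=b(y)$ and $L=L(y)$ be the mean and covariance matrix of $\mathbf 1_S$ under $\mu_y$. Then $L_{ii}=b_i(1-b_i)$, and full support gives $L\succ0$.

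Call $p$ **admissible** if, for all $y>0$:

- **(A1)** $L_{ij}\le0$ for $i\ne j$, and $L\mathbf 1\ge0$;
- **(A2)** $L\preceq\mathrm{Diag}(b)$.

Setting variables to $1$ preserves admissibility, because it replaces $L$ by a principal submatrix. Setting variables to $0$ also preserves it, by taking limits.

Write $g=\sum_Tg_Ty^T$, put $\zeta=2^{-12n-4}/g(\mathbf 1)$, and define

$$p(y)=g(w)\prod_{i=1}^n(1+\zeta y_i),\qquad w_i=\frac{y_i+\zeta}{1+\zeta y_i}. \tag{2}$$

This polynomial is multiaffine, with coefficients $c_S=\sum_Tg_T\zeta^{|S\triangle T|}$.

**Lemma 4.** The polynomial (2) is admissible. Moreover,

$$\zeta^n\le c_S\le g(\mathbf 1),\qquad c_S\ge g_S,\qquad \sum_S(c_S-g_S)\le0.1\,e^{-7n}.$$

*Proof.* The first two bounds are immediate. The sum equals $((1+\zeta)^n-1)g(\mathbf 1)$, which is at most $2^{-11n-4}\le0.1\,e^{-7n}$.

For admissibility, draw $(T,S)$ with probability proportional to $g_T\zeta^{|S\triangle T|}y^S$. Then $S\sim\mu_y$, and $T$ has law proportional to $g_Tw^T$. Let $\beta$ and $L'$ be the mean and covariance of $\mathbf 1_T$. The two properties of stable polynomials and homogeneity give

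$$L'_{ij}\le0\ \ (i\ne j),\qquad L'\preceq\mathrm{Diag}(\beta),\qquad L'\mathbf 1=0.$$

Here we used $L'-\mathrm{Diag}(\beta)=\mathrm{Diag}(w)\,\nabla^2\log g(w)\,\mathrm{Diag}(w)$.

Given $T$, the events $i\in S$ are independent, with probabilities $\pi_i+\theta_i\mathbf 1_{i\in T}$, where

$$\pi_i=\frac{\zeta y_i}{1+\zeta y_i},\qquad \pi_i+\theta_i=\frac{y_i}{y_i+\zeta},\qquad 0<\theta_i<1.$$

Thus $b_i=\pi_i+\theta_i\beta_i$, and $L_{ij}=\theta_i\theta_jL'_{ij}\le0$ for $i\ne j$.

The number $b_i$ is a convex combination of $\beta_i$, $1$ and $0$, with weight $\theta_i$ on $\beta_i$. Concavity of $s(1-s)$ gives $L_{ii}\ge\theta_iL'_{ii}$. Hence $(L\mathbf 1)_i\ge\theta_i(L'\mathbf 1)_i=0$, which proves (A1).

Finally, (A2) follows from

$$\mathrm{Diag}(b)-L=\mathrm{Diag}(\theta)\big(\mathrm{Diag}(\beta)-L'\big)\mathrm{Diag}(\theta)+\mathrm{Diag}(b_i^2-\theta_i^2\beta_i^2)\succeq0.\qquad∎$$

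From now on, every admissible polynomial is either (2) or is obtained from it by setting variables to $0$ or $1$. All of these satisfy $|\log c_S|\le\Lambda$ for one polynomially bounded $\Lambda$. They can be evaluated exactly at nonnegative rational points. Since they are multiaffine, $b(y)$ and $L(y)$ can also be computed exactly.

### 3.3 The dual function

For admissible $p$ and $a\in[0,1]^E$, define

$$f(a)=f_p(a)=\inf_{y>0}\{\log p(y)-\langle a,\log y\rangle\}.$$

**Lemma 5.**

(a) If a distribution $\nu$ on subsets of $E$ has mean $a$, then $f(a)\ge\sum_S\nu(S)\log(c_S/\nu(S))$.

(b) Each $a\in(0,1)^E$ equals $b(y)$ for a unique $y$, and this $y$ attains the infimum. Moreover, $\nabla f(a)=-\log y$ and $\nabla^2f(a)=-L(y)^{-1}$.

(c) On the closed cube, $|f|\le\Lambda+n$ and $|f(a)-f(a')|\le2n(\Lambda+1)\|a-a'\|_\infty^{1/2}$.

(d) The function $f(a)+\sum_ia_i\log a_i$ is concave.

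(e) Let $E=F\sqcup J\sqcup Z$ and $p'(y_F)=p(y_F,\mathbf 1_J,0_Z)$. If $a_Z=0$, then $f_{p'}(a_F)\ge f_p(a)$.

(f) The function $f$ can be evaluated to any precision in polynomial time. Given rational $a\in[\delta,1-\delta]^E$ and $\xi>0$, one can find in polynomial time a rational $y$ with $\|b(y)-a\|\le\xi$. Its bit length is polynomial in $n$, $\Lambda$, $\log(1/\delta)$ and $\log(1/\xi)$, independently of $a$.

*Proof.* Part (a) is Jensen's inequality.

For (b), let $\varphi(z)=\log p(e^z)-\langle a,z\rangle$. Its gradient is $b(e^z)-a$ and its Hessian is $L(e^z)\succ0$. Also,

$$\varphi(z)\ge-\Lambda+\sum_i\big(\max(z_i,0)-a_iz_i\big).$$

So $\varphi$ is strictly convex, and coercive when $a$ is interior. The inverse function theorem gives the derivative formulas.

For (c), the last display and the choice $z=0$ give $-\Lambda\le f\le\Lambda+n$. Next,

$$\frac{b_i}{1-b_i}=y_i\,\frac{\partial_ip}{p|_{y_i=0}},\qquad\text{so}\qquad \Big|\log y_i-\log\frac{b_i}{1-b_i}\Big|\le2\Lambda. \tag{3}$$

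Hence all partial derivatives of $f(a)-\sum_iH(a_i)$ are at most $2\Lambda$ in absolute value. Cauchy–Schwarz and $\int_0^1(1+\log s)^2ds=1$ give

$$|s\log s-s'\log s'|\le|s-s'|^{1/2}\qquad(s,s'\in[0,1]). \tag{4}$$

This proves (c) in the interior. The function $f$ is finite, concave and upper semicontinuous, so it is continuous along segments. The bound therefore extends to the boundary.

For (d), the Hessian in the interior is $\mathrm{Diag}(a)^{-1}-L^{-1}$, which is negative semidefinite by (A2).

For (e), take $y_J=\mathbf 1$ and let $y_Z\to0$ in the infimum.

For (f), inequality (3) places the minimizer of $\varphi$ in the box $\|z\|_\infty\le2\Lambda+\log(1/\delta)$. Minimize over this box and round $e^z$ to a rational vector, with total objective error at most $\xi^2/2$. Since $\nabla^2\varphi\preceq\mathrm{Id}$, the gradient there has norm at most $\xi$. This also evaluates $f$ at interior points, and (c) handles the boundary. ∎

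The matrix $L$ may be very badly conditioned. The next one-sided Taylor bound does not depend on its condition number.

**Lemma 6.** Fix $y>0$ and a vector $h$, and put $u=Lh$. If $|\eta|\,\|h\|_1\le1$, then

$$f(b+\eta u)\ge f(b)-\eta\langle u,\log y\rangle-\tfrac12\eta^2h^\top Lh-|\eta|^3\|h\|_1^3.$$

*Proof.* Let $X(S)=\langle h,\mathbf 1_S-b\rangle$. Under $\mu_y$, we have $\mathbb EX=0$, $\mathbb EX^2=h^\top Lh$ and $|X|\le\|h\|_1$. Thus $\nu=(1+\eta X)\mu_y$ is a distribution, and its mean is $b+\eta u$. By Lemma 5(a,b),

$$f(b+\eta u)\ge f(b)-\eta\langle u,\log y\rangle-\mathbb E\big[(1+\eta X)\log(1+\eta X)\big].$$

For $|s|\le1$,
$$(1+s)\log(1+s)=s+\sum_{j\ge2}\frac{(-s)^j}{j(j-1)}\le s+\frac{s^2}2+|s|^3.$$
Substituting $s=\eta X$ completes the proof. ∎

## 4. The relaxation

Let $f=f_p$ for the polynomial (2). Consider

$$\max\Big\{\Phi(x,a):=f(a)+\sum_ia_i\log x_i\ :\ x\in P,\ \ 0\le a\le x,\ \ \mathbf 1^\top a=t\Big\}. \tag{R}$$

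**Lemma 7.** In polynomial time one can find a rational feasible point of (R) with $\Phi\ge\log\mathrm{OPT}-0.01$.

*Proof.* Write

$$\Phi(x,a)=\Big(f(a)+\sum_ia_i\log a_i\Big)-\sum_ia_i\log\frac{a_i}{x_i}.$$

This is concave, by Lemma 5(d) and the joint convexity of relative entropy. On the feasible region it is continuous, polynomially bounded and efficiently evaluable. So (R) can be solved to within $0.01$.

Let $B^*$ be an optimal basis, and put $\nu(S)=g_S/\mathrm{OPT}$ for $S\subseteq B^*$. If $a$ is the mean of $\nu$, then $(\mathbf 1_{B^*},a)$ is feasible. Lemma 5(a) and $c_S\ge g_S$ give $\Phi(\mathbf 1_{B^*},a)=f(a)\ge\log\mathrm{OPT}$. ∎

## 5. Directions of positive curvature

We use two convex corrections:

$$\psi_1(s)=s\log s+4.2s^2,\qquad \psi_2(s)=-2.1H(s).$$

Their second derivatives are $\psi_1''(s)=1/s+8.4$ and $\psi_2''(s)=2.1/(s(1-s))$.

Fix an admissible polynomial and $y>0$, and put $\sigma=\min_ib_i(1-b_i)$. Call a subspace $W$ **$\psi$-good at $y$** if there is $h\ne0$ such that $u=Lh$ lies in $W$ and

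$$h^\top Lh\le\sum_i\big(\psi''(b_i)-0.2\big)u_i^2,\qquad \|h\|\le\frac{4n}{\sigma}\|u\|. \tag{5}$$

The first inequality says that $f(a)+\sum_i\psi(a_i)$ has positive curvature at $b$ in direction $u$. The second will allow steps of inverse-polynomial length.

The first lemma applies while many coordinates are fractional.

**Lemma 8.** Suppose $\mathbf 1^\top b\le1.01t$. Let $W$ be supported on a set of $m\ge8t$ coordinates, with $\dim W\ge m/2-1$. Then $W$ is $\psi_1$-good at $y$.

*Proof.* Put $D=\mathrm{Diag}(b)$ and $A=\mathrm{Id}-D^{-1/2}LD^{-1/2}$. By (A2) and $L\succ0$, we have $0\preceq A\prec\mathrm{Id}$. Also $A_{ii}=b_i$, so $\operatorname{tr}A\le1.01t$. Hence at most $2t-1$ eigenvalues of $A$ exceed $0.505$.

Let $W'$ consist of those $u\in W$ for which $D^{-1/2}u$ is orthogonal to the corresponding eigenvectors. Then
$$\dim W'\ge m/2-2t\ge m/4.$$

The positive semidefinite matrix $D^{-1/2}AD^{-1/2}$ has unit diagonal. Since $W'$ is supported on $m$ coordinates, the compression of this matrix to $W'$ has trace at most $m$. So there is a nonzero $u\in W'$ such that $v=D^{-1/2}u$ satisfies $v^\top Av\le4\|u\|^2$.

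Put $h=L^{-1}u=D^{-1/2}(\mathrm{Id}-A)^{-1}v$. Then

$$h^\top Lh=v^\top(\mathrm{Id}-A)^{-1}v\le\|v\|^2+\frac{v^\top Av}{0.495}\le\sum_i\frac{u_i^2}{b_i}+8.1\|u\|^2.$$

Also $\|h\|\le\|u\|/(0.495\,\sigma)$. Both parts of (5) follow. ∎

The second lemma is the central step. Its hypothesis is exactly what Lemma 3 supplies.

**Lemma 9.** Let the polynomial have $m\ge1$ variables, and let $W\subseteq\mathbb R^m$. Suppose that either $\dim W>m/2$, or $\dim W=m/2$ and $W\perp\mathbf 1$. Then $W$ is $\psi_2$-good at every $y$.

*Proof.* Form a graph on $\{0,1,\dots,m\}$ with edge weights $\omega_{ij}=-L_{ij}$ and $\omega_{0i}=(L\mathbf 1)_i$, for distinct $i,j\ge1$. These weights are nonnegative by (A1). Vertex $i\ge1$ has weighted degree $L_{ii}$. With the convention $h_0=0$,

$$h^\top Lh=\sum_{0\le i<j\le m}\omega_{ij}(h_i-h_j)^2. \tag{6}$$

Take a maximum cut, with sides $U_0\cup\{0\}$ and $U_1$, where $U_0\sqcup U_1=[m]$. Every vertex sends at least half of its weighted degree across the cut. (The cut is used only in this existence proof. The algorithm does not compute it.)

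Choose a set $U$ and a subspace $Y$ as follows.

- **Case 1:** $\dim W+\max(|U_0|,|U_1|)>m$. Let $U$ be a larger one of $U_0,U_1$, and let $Y=\mathbb R^U$.
- **Case 2:** otherwise. Then $\dim W=|U_0|=|U_1|=m/2$ and $W\perp\mathbf 1$. Let $U=U_0$ and $Y=\mathbb R^U+\mathbb R\mathbf 1$.

In both cases $\dim Y+\dim W>m$. Since $L$ is invertible, there is a nonzero $h\in Y$ with $u=Lh\in W$. Write $h=z+c\mathbf 1$, where $z$ is supported on $U$, and $c=0$ in Case 1.

In both cases $c\,\mathbf 1^\top u=0$. Also, $h$ equals $c$ on the entire side of the cut opposite to $U$. This includes vertex $0$ when it lies on that side, which happens only in Case 1. Keeping only the cut edges at $U$ in (6), and then applying Cauchy–Schwarz, gives

$$\frac12\sum_iL_{ii}z_i^2\ \le\ h^\top Lh\ =\ z^\top u\ \le\ \Big(\sum_iL_{ii}z_i^2\Big)^{1/2}\Big(\sum_i\frac{u_i^2}{L_{ii}}\Big)^{1/2}.$$

Consequently,

$$h^\top Lh\le2\sum_i\frac{u_i^2}{b_i(1-b_i)},\qquad \|z\|\le\frac2\sigma\|u\|.$$

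Since $0.1/(b_i(1-b_i))\ge0.4$, the first part of (5) holds.

In Case 2,
$$0=\mathbf 1^\top Lh=\sum_i\omega_{0i}(z_i+c),\qquad \sum_i\omega_{0i}=\mathbf 1^\top L\mathbf 1>0.$$
So $|c|\le\|z\|_\infty$. In both cases, therefore, $\|h\|\le(1+\sqrt m)\|z\|\le4n\|u\|/\sigma$. ∎

## 6. Reaching a smaller face in polynomial time

**Lemma 10.** Let $\psi\in\{\psi_1,\psi_2\}$, and let

$$\Psi(a)=f(a)+\sum_i\psi(a_i)+\langle\ell,a\rangle,$$

where $\ell$ is polynomially bounded and efficiently computable to any precision. Let $Q\subseteq[0,1]^E$ be a polytope as in §3.1, and let $W\neq\{0\}$ be the linear space parallel to it. Suppose that $W$ is $\psi$-good at every $y$ for which $b(y)$ is within $\ell_1$-distance $0.01$ of $Q$.

Given rational $a^0\in Q$ and $\epsilon>0$, one can find a rational point $a'$ on a proper face of $Q$ with $\Psi(a')\ge\Psi(a^0)-\epsilon$. The algorithm is deterministic and takes time polynomial in the input size and $1/\epsilon$.

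*Proof.* By Lemma 5(c) and (4), there is a polynomially bounded $G\ge1$ such that

$$|\Psi(a)-\Psi(a')|\le G\|a-a'\|_\infty^{1/2}\quad\text{on the cube}. \tag{7}$$

Choose an inverse-polynomial rational $\delta\le1/(200n)$ with $G\sqrt\delta\le\epsilon/4$. For $a\in Q$, put $\bar a=\delta\mathbf 1+(1-2\delta)a$. We track $\Psi(\bar a)$, which differs from $\Psi(a)$ by at most $\epsilon/4$.

*Finding a direction.* At the current point $a$, compute a rational $y$ with $\|b-\bar a\|\le\xi$, where $\xi\le\delta/2$ is fixed below. Then

$$b\in[\delta/2,1-\delta/2]^E,\qquad \sigma\ge\delta/4,\qquad \|b-a\|_1\le0.01.$$

Put $R=16n/\delta$. By (5), the rational quadratic form

$$q(u)=\sum_i\big(\psi''(b_i)-0.1\big)u_i^2-u^\top L^{-1}u-\frac{\|L^{-1}u\|^2}{20R^2}$$

takes a positive value on $W$. Symmetric Gaussian elimination finds a rational $u\in W$ with $q(u)>0$ and $\|u\|_\infty=1$. Put $h=L^{-1}u$. Since $\psi''(b_i)\le10/\delta$, we obtain

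$$\sum_i\psi''(b_i)u_i^2-h^\top Lh\ge0.1,\qquad \|h\|^2\le200nR^2/\delta.$$

On $[\delta/4,1-\delta/4]$ we have $|\psi'''|=O(\delta^{-2})$. Apply Lemma 6 to $f$ and Taylor's theorem to $\psi$. This gives a polynomially bounded integer $K\ge4/\delta$, depending only on $n$ and $\delta$, such that

$$\Psi(b+\eta u)\ge\Psi(b)+\eta\langle\nabla\Psi(b),u\rangle+\frac{\eta^2}{20}-K|\eta|^3\qquad(|\eta|\le1/K). \tag{8}$$

Set

$$\eta_0=\frac1{40K},\qquad \Delta=\min\Big(\frac\epsilon4,\frac{\eta_0^2}{240}\Big),$$

and fix an inverse-polynomial $\xi\le\delta/2$ with $2G\sqrt\xi\le\Delta$.

*Taking a step.* The gradient has the explicit entries $-\log y_i+\psi'(b_i)+\ell_i$. By approximating them, choose the sign of $u$ so that $\langle\nabla\Psi(b),u\rangle\ge-\Delta$. Let $s$ be the largest number in $[0,\eta_0]$ with $a+su\in Q$, and replace $a$ by $a+su$.

The point $\bar a$ moves by $\eta u$, where $\eta=(1-2\delta)s$. By (7) and (8), the change in $\Psi(\bar a)$ is at least

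$$\frac{\eta^2}{40}-\eta\Delta-2G\sqrt\xi\ \ge\ \frac{s^2}{80}-2\Delta.$$

If $s<\eta_0$, the new point lies on a proper face, and we stop. Otherwise $\Psi(\bar a)$ has increased by at least $\Delta$, and we repeat.

By (7), there are at most $G/\Delta+1$ iterations. Only the last can decrease $\Psi(\bar a)$. The total loss in $\Psi(a)$ is therefore at most $2\Delta+2G\sqrt\delta\le\epsilon$.

*Bit lengths.* Represent $W$ by its reduced echelon basis. By Lemma 5(f), the bit lengths of $y$, and hence of $u$, are polynomially bounded independently of the current point. A step length is either $\eta_0$ or is determined by one defining inequality of $Q$. So each step multiplies a common denominator of the coordinates of $a$ by an integer of polynomial length. Bit lengths therefore grow only additively. This remains true over successive calls on faces of a fixed polytope. ∎

## 7. Proof of Theorem 1

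Use $\epsilon=1/(100n)$ in every call to Lemma 10.

### Step 1: Solve the relaxation

Take $(x^0,a^0)$ from Lemma 7. Whenever $a_i^0=0$, reset $x_i^0=0$. This preserves feasibility and the objective value.

Put $\rho_i=a_i^0/x_i^0$ if $a_i^0>0$, and $\rho_i=1$ otherwise. Then $0<\rho_i\le1$ and $a^0=\rho\circ x^0$, where $\circ$ is the coordinatewise product.

### Step 2: Reduce to fewer than $8t$ fractional coordinates

Define

$$Q^*=\{\rho\circ x:\ x\in P,\ \rho^\top x=t\},\qquad \Psi_1(a)=f(a)+\sum_i\psi_1(a_i)-\sum_ia_i\log\rho_i.$$

For $a=\rho\circ x\in Q^*$, we have $\Psi_1(a)=\Phi(x,a)+4.2\|a\|^2$.

The minimal face of $Q^*$ containing $a$ is parallel to $(\rho\circ W(x))\cap\mathbf 1^\perp$. By Lemma 3, this space is supported on $F(x)$ and has dimension at least $|F(x)|/2-1$. Every $b$ within $\ell_1$-distance $0.01$ of the face satisfies $\mathbf 1^\top b\le1.01t$.

So, while $|F(x)|\ge8t$, Lemma 8 allows us to apply Lemma 10 to this face. Start at $a^0$. Each call lowers the dimension of the minimal face, so there are at most $n$ calls. We end at a point $a^1=\rho\circ x^1$ with

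$$|F(x^1)|<8t,\qquad \Psi_1(a^1)\ge\log\mathrm{OPT}-0.02.$$

Since $\sum_ia_i^1\log x_i^1\le0$, it follows that

$$f(a^1)\ge\log\mathrm{OPT}-4.2\|a^1\|^2-0.02. \tag{9}$$

### Step 3: Round the remaining coordinates

For $x\in P$, let $p_x$ be obtained from $p$ by substituting the integral coordinates of $x$. It is an admissible polynomial in the variables indexed by $F(x)$. Define

$$\Omega(x)=f_{p_x}\big(x_{F(x)}\big)-2.1\sum_{i\in F(x)}H(x_i).$$

For integral $x$, this equals $\log p(x)$.

Put $F=F(x^1)$. Obtain $x^2$ from $x^1$ by replacing $x_i^1$ with $a_i^1$ for each $i\in F$. Then $0\le x^2\le x^1$, so $x^2\in P$. Also $F(x^2)=F$. Lemma 5(e) gives

$$\Omega(x^2)\ge f(a^1)-2.1\sum_{i\in F}H(a_i^1). \tag{10}$$

Start at $x=x^2$. While $x$ is not integral, apply Lemma 10 with the polynomial $p_x$, the correction $\psi_2$, and $\ell=0$. Take $Q$ to be the minimal face of $P$ containing $x$, viewed in the coordinates $F(x)$. Lemmas 3 and 9 verify the hypothesis.

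By Lemma 5(e), substituting coordinates that have newly become integral cannot decrease the potential. So each call lowers the dimension of the face and decreases $\Omega$ by at most $\epsilon$. After at most $n$ calls we reach $\mathbf 1_I$ for an independent set $I$. By (9) and (10),

$$\log p(\mathbf 1_I)\ge\log\mathrm{OPT}-0.03-\Big(4.2\|a^1\|^2+2.1\sum_{i\in F}H(a_i^1)\Big). \tag{11}$$

Extend $I$ to a basis $B$, and output $B$.

### Bounding the loss

Let $\phi(s)=4.2s^2+2.1H(s)$. It is concave on $[0,1]$, since
$$\phi''(s)=8.4-\frac{2.1}{s(1-s)}\le0.$$
Let $\lambda s+\kappa$ be its tangent line at $s=1/8$. Then $\kappa\ge\phi(0)=0$, and $\lambda=1.05+2.1\log7>4.2$.

A coordinate $i\in F$ contributes at most $\lambda a_i^1+\kappa$ to the bracket in (11). Any other coordinate contributes $4.2(a_i^1)^2\le\lambda a_i^1$. Since $\sum_ia_i^1=t$, $|F|<8t$ and $H(1/8)<0.377$, the bracket is at most

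$$\lambda t+8t\kappa=8t\,\phi(1/8)=\big(0.525+16.8\,H(1/8)\big)t<6.86\,t.$$

Hence $p(\mathbf 1_I)\ge e^{-6.9t}\,\mathrm{OPT}$. Finally, Lemma 4 and $\mathrm{OPT}\ge1$ give

$$g(\mathbf 1_B)\ge g(\mathbf 1_I)\ge e^{-6.9t}\,\mathrm{OPT}-0.1\,e^{-7n}\ge\big(e^{0.1t}-0.1\big)e^{-7t}\,\mathrm{OPT}\ge e^{-7t}\,\mathrm{OPT}.$$

The algorithm solves (R) once and calls Lemma 10 at most $2n$ times. It is therefore deterministic and runs in polynomial time. ∎

**Remark.** Together with the hardness result [11], Corollary 2 shows that the best polynomial-time factor for general matroids is $e^{\Theta(\min(r,d))}$, unless P = NP. The best constant in the exponent remains open. For uniform matroids, the constant $1$ of [2, 3] is better than our $7$.
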